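\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathbb J}
\newcommand{\dv}{\boldsymbol\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\llbracket #1\rrbracket}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title[Gibbs dynamics for 2D fractional NLS]{Invariant Gibbs dynamics for the fractional cubic Schr\"odinger equation on the two-torus in the full subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

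\begin{abstract}
For every $\frac43<\alpha<2$ we construct a global flow for the defocusing Wick-ordered cubic Schr\"odinger equation on $\T^2$ with dispersion $|k|^\alpha$, defined almost everywhere for the Gibbs measure. The flow is the limit in probability of the truncated flows, and it preserves the measure. Such a flow was known for $\alpha>\frac{29}{15}$. The exponent $\frac43$ is the threshold of probabilistic scaling, and the Wick-ordered nonlinearity ceases to exist there. The range includes $\frac43<\alpha\le\frac32$, where the potential energy diverges and the Gibbs measure cannot be constructed from a density. The proof passes to Gaussian coordinates, writes the vector field as the divergence of a small antisymmetric matrix, and propagates the smoothness of observables by an induction on scales.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
We consider the equation
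\begin{equation}\label{eq}
i\partial_tu=\om u+\wick{|u|^2u},\qquad \om=1+|D|^\alpha,\qquad (t,x)\in\R\times\T^2,
\end{equation}
with $1<\alpha<2$. The constant in $\om$ can be removed by a phase rotation. The question is whether the Gibbs measure of \eqref{eq} carries a well-defined dynamics which preserves it.

Questions of this type go back to Lebowitz--Rose--Speer \cite{LRS} and Bourgain \cite{B94}. For $\alpha=2$ on $\T^2$, the cubic case is due to Bourgain \cite{B96} and higher powers to Deng--Nahmod--Yue \cite{DNY24}. On the circle, the range $1<\alpha<2$ was settled by Sun--Tzvetkov \cite{ST} and Liang--Wang \cite{LW}. The two-dimensional fractional problem was taken up by Wang--Yue--Zhang--Zhao \cite{WYZZ}, who solved it for $\alpha>\frac{29}{15}$ with random averaging operators. They suggest that the random tensor theory of \cite{DNY22} might reach $\alpha>\frac{14}9$, and they leave the optimal range open.

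Two thresholds lie below these values. The Wick-ordered potential energy at frequency $N$ has variance of order $N^{6-4\alpha}$, so the construction of the Gibbs measure from a density \cite{FP} stops at $\alpha=\frac32$. Next, a mode of frequency $N$ takes part in about $N^{4-\alpha}$ resonances, which change it in unit time by the relative amount $N^{2-3\alpha/2}$. Thus the problem is subcritical for the probabilistic scaling of \cite{DNY22} exactly when $\alpha>\frac43$. We treat this whole range.

For wave equations, dynamics beyond the first threshold were constructed in \cite{Br,BDNY,LTW}. We know of no earlier convergence theorem of this kind for a Schr\"odinger equation.

\subsection{Setup and main results}
Give $\T^2$ total mass one, and regard $L^2(\T^2;\mathbb C)$ as a real Hilbert space. Let $\mu$ be the law of
\[
W=\sum_{k\in\Z^2}\om_k^{-1/2}g_ke^{ik\cdot x},\qquad \om_k=1+|k|^\alpha,
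\]
where the real and imaginary parts of the $g_k$ are independent standard Gaussians. Fix a smooth even function $0\le\chi\le1$, supported in the unit ball and equal to $1$ near $0$. Put $\chi_N=\chi(D/N)$, $\sigma^N=\E|\chi_NW(x)|^2$, and
\[
V^N(u)=\frac14\int\big(|\chi_Nu|^4-4\sigma^N|\chi_Nu|^2\big)dx,\qquad d\rho_N=Z_N^{-1}e^{-V^N}d\mu .
\]
The truncated equation is
\[
i\partial_tu=\om u+\mathcal N_N(u),\qquad \mathcal N_N(u)=\nabla V^N(u)=\chi_N\big((|\chi_Nu|^2-2\sigma^N)\chi_Nu\big).
\]
Its flow $\mathcal F^N_t$ is global and preserves $\rho_N$.

\begin{thm}\label{thm1}
Let $\frac43<\alpha<2$ and $s<\frac\alpha2-1$. The measures $\rho_N$ converge weakly on $H^s(\T^2)$ to a probability measure $\rho$. Each Fourier coefficient of $\mathcal N_N(u)$ converges in $\rho$-measure. We denote the limit by $\wick{|u|^2u}$.
\end{thm}

\begin{thm}\label{thm2}
For the same $\alpha$ and $s$, there is a measurable map $u\mapsto(\mathcal F_tu)_{t\in\R}$ from $H^s$ to $C(\R;H^s)$ with the following properties.
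\begin{enumerate}
\item Let $u_N$ be any random variables with laws $\rho_N$ which converge in probability in $H^s$ to some $u$. Then for every $T>0$,
\[
\sup_{|t|\le T}\|\mathcal F^N_tu_N-\mathcal F_tu\|_{H^s}\longrightarrow0\quad\text{in probability}.
\]
\item For $\rho$-almost every $u$, the function $t\mapsto\mathcal F_tu$ solves \eqref{eq} with datum $u$, in the integrated form, for each Fourier coefficient.
\item For all $t,t'$ we have $(\mathcal F_t)_\#\rho=\rho$, and $\mathcal F_{t+t'}=\mathcal F_t\circ\mathcal F_{t'}$ holds $\rho$-almost everywhere.
\end{enumerate}
Property (1) determines $\mathcal F$ up to a null set. Neither $\rho$ nor $\mathcal F$ depends on $\chi$.
\end{thm}

\begin{rem}
The range of $\alpha$ is optimal for \eqref{eq} in the following sense. Under $\mu$, the variance of the zeroth coefficient of $\mathcal N_N$ is comparable to a truncation of $\sum_{p,q}(\om_p\om_q\om_{p+q})^{-1}$. This series diverges exactly when $\alpha\le\frac43$. We prove nothing about renormalized equations in that range.
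\end{rem}

\begin{rem}
The convergence in Theorem \ref{thm2} is in probability, for smooth truncations started from their own Gibbs measures. In \cite{WYZZ} it is almost sure, for sharp truncations of a fixed datum. Whenever $\rho_N\to\rho$ in total variation, as in the density construction, a maximal coupling lets us take $u_N=u$ in (1). For $\alpha\le\frac32$ one expects $\rho\perp\mu$, as in \cite{LTW}. We neither prove nor use this.
\end{rem}

\subsection{Main difficulties and ideas}

\subsubsection{The divergent potential energy}
We follow the heat flow transport of Kim--Milman \cite{KM}, in its Polchinski form \cite{Sh,BBD}, for a short time. The effective potential is expanded to finite order, with kernel bounds in the style of \cite{BK}. In the new coordinates, the Gibbs measure has a bounded density with respect to $\mu$ on bounded sets. Large fields are controlled by the method of Barashkov--Gubinelli \cite{BG}.

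\subsubsection{Large linearizations}
For fixed $m\neq0$, the modes $|k|\sim N$ with $\om_{k+m}-\om_k=O(1)$ fill a strip with about $N^{3-\alpha}$ points, which carries mass $N^{3-2\alpha}$. So for $\alpha<\frac32$ a small change of the low modes moves the high modes by a large amount in $L^2$, and their effect back on the low modes has to cancel.

We avoid estimating the linearized equation, and let the vector field act on observables. In Gaussian coordinates the nonlinearity is essentially the Gaussian divergence $\dv(Q)$ of an antisymmetric matrix. Its action on a smooth observable is controlled by the operator norm of the time average of $Q$, and the cancellation is automatic. Related uses of Gaussian calculus for generators appear in \cite{AF,GP}.

\subsubsection{Induction on scales}
Suppose that the flow at scale $M$ is smooth at distance $M^{-\eta}$ in Gaussian directions. Then the modes up to $M^K$ can be added perturbatively, to any order. The expansion is a polynomial in the new modes. Hypercontractivity and a Newton step then give the same smoothness at scale $M^K$, with constants that do not deteriorate. As in \cite{DNY24}, the action of the lowest modes on the high ones is resummed into a linear isometry.

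\subsubsection{Fractional counting}
We count lattice points near the same two families of curves as \cite{WYZZ}. For the convex family we replace the bound $N^{8/3-\alpha}$ of that paper by $N^{2/3}$, up to logarithms. This is exactly what $\alpha>\frac43$ requires.

\subsection{Notations and choice of parameters}
Put
\[
\beta=1-\tfrac\alpha2,\qquad \eps=\tfrac{3\alpha}2-2,\qquad\text{so that}\quad \alpha=4\beta+2\eps .
\]
Fix $\kappa>0$, as small as we please in terms of $\alpha$, and an even integer $p_0>2/\kappa$. The letter $c$ denotes small positive constants depending only on these. We write $P_L$ for the Littlewood--Paley projections, $\mathcal C^s=B^s_{\infty,\infty}$, and $X$ for the closure of the smooth functions in the norm
\[
\|u\|_X=\sup_LL^{-\beta-\kappa}\|P_Lu\|_{L^{p_0}} .
\]
Let $L_t=t^{-1/\alpha}$. The operator $e^{-t\om}$ is convolution with a positive measure, and $\|P_Le^{-t\om}\|_{L^\infty\to L^\infty}\lesssim_A(1+tL^\alpha)^{-A}$. Hence
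\begin{equation}\label{heat}
\|e^{-t\om}u\|_{L^\infty}\lesssim L_t^{\beta+2\kappa}\|u\|_X,\qquad 0<t\le1 .
\end{equation}
We write $\J$ for multiplication by $-i$, and $\mathcal R_t=e^{-it\om}$. The variable $g=\om^{1/2}W$ is a standard Gaussian. Its law is again denoted by $\mu$, and $\|g\|_X$ means $\|W\|_X$.

Section \ref{s2} develops the calculus of observables, and Section \ref{s3} the Gaussian coordinates. Section \ref{s4} bounds $Q$. The induction is in Section \ref{s5}, and the theorems are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Tame functions}
Let $M$ be a large parameter, and let $E$ be a space spanned by Fourier modes with $|k|\le M^C$, equipped with the standard Gaussian measure $\mu$. Functions on $E$ may depend on $M$ and on auxiliary parameters. All bounds are uniform in these.

For $F$ with values in a normed space, and $a\ge M^{-C}$, we write $F\prec a$ if
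\[
\|F\|_{L^p(\mu)}\le C_{p,\nu}M^\nu a\qquad\text{for all }p<\infty,\ \nu>0 .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O_A(M^{-A})$ for every $A$. Both notions are stable under maxima or intersections over polynomially many parameters. By Sobolev embedding, the same is true for a time parameter in which $F$ is polynomially Lipschitz.

Let $g'$ be an independent copy of $g$. The rotations $(g,g')\mapsto(g\cos z+g'\sin z,\ g'\cos z-g\sin z)$ have the generator
\[
\mathbf D=g'\cdot\nabla_g-g\cdot\nabla_{g'} .
\]
Let $R$ be a positive power of $M$. A smooth function $F$ is \emph{$R$-tame} if $\mathbf D^nF\prec M^CR^n$ for all $n\ge0$, with $C$ independent of $n$. For a vector field $v$ put $\dv v=g\cdot v-\operatorname{div}v$. For a matrix field $Q$, let $\dv(Q)$ be the vector field obtained by applying $\dv$ to each row.

\begin{lem}\label{tame}
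\begin{enumerate}
\item If $F$ is $R$-tame and $F\prec a$, then $\mathbf D^nF\prec R^na$. If $F$ takes values in a Euclidean space, then $|\nabla F|\prec Ra$.
\item A scalar $F$ is $R$-tame if and only if $|\nabla^nF|\prec M^CR^n$ for all $n$ and some $C$. Thus $R$-tame functions form an algebra, stable under partial derivatives and under $\mathcal R_t$.
\item Suppose that $F$ is $M^C$-tame for some $C$, and that for each $A$ there is an $R$-tame $F_A$ with $F-F_A\prec M^{-A}$. Then $F$ is $R$-tame.
\item If $Q$ and $F$ are $R$-tame, $Q$ is antisymmetric, $\|Q\|_{\rm op}\prec\theta$ and $F\prec a$, then $\dv(Q)\cdot\nabla F\prec\theta R^2a$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\mathbf D$ generates isometries of $L^p$, the Landau--Kolmogorov inequality gives $\|\mathbf D^nF\|_p\lesssim\|F\|_p^{1-n/m}\|\mathbf D^mF\|_p^{n/m}$. Take $m$ large, and note that $\mathbf DF=\nabla F\cdot g'$.

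(2) By Mehler's formula, the average of $\mathbf D^{2n}F$ over $g'$ is a polynomial of degree $n$ in the Ornstein--Uhlenbeck operator, applied to $F$. Conversely, $\mathbf D=\dv_{g'}\nabla_g-\dv_g\nabla_{g'}$ costs one derivative in $g$ on functions which are polynomials of bounded degree in $g'$. Both implications now follow from Meyer's inequalities \cite[Section 1.5]{Nu}.

(3) Apply (1) to $F_A$ and to $F-F_A$, with $A$ large in terms of $n$.

(4) By antisymmetry, $\dv(Q)\cdot\nabla F=\dv v$ with $v=Q^T\nabla F$. By (1), $|v|\prec\theta Ra$, and then $|\nabla v|\prec\theta R^2a$. Use $\|\dv v\|_p\lesssim\|v\|_p+\|\nabla v\|_p$.
\end{proof}

\subsection{Short-time expansions}
For a matrix field $Q$, write $\av Q\prec\theta$ if
\[
\Big\|\int_I\mathcal R_{-t}\,Q(\mathcal R_tg)\,\mathcal R_t\,dt\Big\|_{\rm op}\prec|I|^{1/2}\theta\qquad\text{for all intervals }I\subset[-1,1].
\]
This follows from $\|Q\|_{\rm op}\prec\theta$, and it is stable under multiplying $Q$ by Fourier projections. Call a vector field
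\[
Y=\J\om g+\dv(Q)+B
\]
\emph{admissible} if $Q$ is antisymmetric, $Q$ and $B$ are $R$-tame, $\av Q\prec1$, $|B|\prec1$, and the flow $\Phi_t$ of $Y$ preserves a measure whose density with respect to $\mu$ is bounded above and below. The flow is then global almost everywhere.

\begin{lem}\label{short}
Let $Y$ be admissible, $|h|\le R^{-5}$ and $A>0$. There is a differential operator $\mathcal D_h$ of bounded order, with $\mathcal D_h1=1$, such that for every $R$-tame $F\prec a$,
\[
\mathcal D_hF\prec a,\qquad F\circ\Phi_h-\mathcal D_h(F\circ\mathcal R_h)\prec M^{-A}a .
\]
Its coefficients are time integrals of polynomials in the derivatives of the functions $Y\circ\mathcal R_t$ and in $g$. If $Y'$ is also admissible, with $\av{Q-Q'}\prec\theta$ and $|B-B'|\prec\theta$, then $(\mathcal D_h-\mathcal D_h')F\prec\theta a$.
\end{lem}

\begin{proof}
Take $h>0$. Let $\mathcal A(t)$ be the derivative along the field $\mathcal R_{-t}(\dv(Q)+B)\circ\mathcal R_t$, and put
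\[
\mathcal A^{(n)}_{s,t}=\int_{s<t_1<\dots<t_n<t}\mathcal A(t_1)\cdots\mathcal A(t_n)\,dt_1\cdots dt_n .
\]
We claim that
\begin{equation}\label{iter}
\mathcal A^{(n)}_{s,t}F\prec\big(|t-s|^{1/2}R^2\big)^na .
\end{equation}
For $n=1$ this is Lemma \ref{tame}(4), applied to the time integral of the rotated $Q$. For $n\ge2$ use
\[
\mathcal A^{(n)}_{s,t}=\mathcal A^{(n)}_{s,r}+\mathcal A^{(n)}_{r,t}+\sum_{0<i<n}\mathcal A^{(i)}_{s,r}\mathcal A^{(n-i)}_{r,t},
\]
and bisect $O(\log M)$ times. By induction, the products created at the $j$th bisection contribute $2^{j(1-n/2)}$ times the right side of \eqref{iter}. The last intervals are negligible, because $\mathcal A(t)F\prec M^Ca$ and $n\ge2$. This proves \eqref{iter}.

Let $\mathcal D_h=\sum_{n\le n_0}\mathcal A^{(n)}_{0,h}$. By Duhamel's formula, the error in the lemma equals
\[
\int_0^h\big[\mathcal A(t)\mathcal A^{(n_0)}_{t,h}(F\circ\mathcal R_h)\big]\circ\mathcal R_{-t}\circ\Phi_t\,dt .
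\]
By invariance this is $\prec M^CR^{-n_0/2}a$, and we take $n_0$ large. The proof of \eqref{iter} also applies to products with one factor $\mathcal A-\mathcal A'$, and then gains $\theta$.
\end{proof}

\section{Structure of the measure and of the equation}\label{s3}

In this section $\chi$ stands for $\chi_N$, and all bounds are uniform in $N$.

\subsection{The a priori bounds}

\begin{prop}\label{apriori}
For all $\kappa',T,\nu>0$ there is $b$ such that
\[
\sup_N\rho_N\Big(\sup_{|t|\le T}\|\mathcal F_t^Nu\|_{\mathcal C^{-\beta-\kappa'}}>b\Big)\le\nu .
\]
\end{prop}

\begin{proof}
We may take $\kappa<\kappa'/2$ in this proof. We first show that
\begin{equation}\label{expm}
\sup_N\int e^Fd\rho_N<\infty,\qquad F(u)=\|u\|_{\mathcal C^{-\beta-\kappa}}+\Big|\int(|\chi u|^2-\sigma^N)dx\Big| .
\end{equation}
Let $W_s=\sqrt2\int_s^\infty e^{-r\om}dB_r$, where $B$ is a cylindrical Brownian motion, with the filtration running from $s=\infty$ to $s=0$. Then $W_0$ has law $\mu$. For $G=V^N$ or $G=V^N-F$, the Bou\'e--Dupuis formula \cite{BD,Us} reads
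\[
-\log\int e^{-G}d\mu=\inf_{v\text{ adapted}}\E\Big[G(W_0+\Theta)+\frac12\int_0^\infty\|v_s\|_2^2\,ds\Big],
\]
where $\Theta=\sqrt2\int_0^\infty e^{-s\om}v_s\,ds$. Put $w_s=\chi W_s$ and $w=w_0$. We write $\wick{w_s^2}$ and $\wick{w_s^3}$ for the Wick powers, ignoring complex conjugates. Substitute
\[
v_s=-\sqrt2\,\chi e^{-s\om}\wick{|w_s|^2w_s}+l_s,
\]
and split $\Theta=Z+h$ accordingly, so that $\|h\|_{H^{\alpha/2}}^2\lesssim\int\|l_s\|_2^2ds$. Let $z=\chi Z$ and $\theta=\chi\Theta$.

Expand $V^N(W_0+\Theta)$. Since $\wick{w_s^3}$ is a martingale, the term linear in $\Theta$ completes a square with the cost. For $G=V^N$ the expectation becomes
\[
c_N+\E\Big[\frac12\int\|l_s\|_2^2ds+\frac14\|\theta\|_4^4+\mathcal E\Big].
\]
Here $c_N$ does not depend on $l$, and $\mathcal E$ is a combination of $\int\wick{w^2}\,z\,\chi h$, $\int\wick{w^2}(\chi h)^2$ and $\int w\,\theta^3$.

By hypercontractivity, $\|\wick{w_s^j}\|_\infty$ has moments $O(L_s^{j\beta+\kappa})$ for $s\le1$, and exponentially small moments for $s\ge1$. Likewise the norms of $w$ in $\mathcal C^{-\beta-\kappa}$, of $\wick{w^2}$ in $\mathcal C^{-2\beta-\kappa}$ and of $Z$ in $\mathcal C^{\beta+\eps}$ have bounded moments. We also claim that
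\begin{equation}\label{res}
\E\|\wick{w^2}z\|_{H^{-\alpha/2}}^2\lesssim1 .
\end{equation}
As $2\beta<\alpha/2$, only the resonant products $F_L=P_L\wick{w^2}\cdot P_{\sim L}z$ need an argument. They have mean zero by parity, so the Poincar\'e inequality bounds $\E\|F_L\|^2$ by the Hilbert--Schmidt norm of the derivative of $F_L$.

A variation of $B$ acts on each $W_s$ through $\om^{-1/2}$ composed with a contraction. The remaining operator, restricted to inputs of frequency $L'$, has $L^2$ operator norm with moments $O(L^{-\eps+C\kappa}\max(1,L'/L)^{\beta+\kappa})$. For the derivative of $z$ this uses $L^{2\beta}\int(1+sL^\alpha)^{-2}L_s^{2\beta}ds\lesssim L^{-2\eps}$. The block with output frequency $L''\lesssim L$ has rank $O(\min(L',L'')^2)$. Hence the Hilbert--Schmidt norm into $H^{-\alpha/2}$ is at most
\[
L^{-\eps+C\kappa}\sum_{L',\ L''\lesssim L}\min(L',L'')(L'L'')^{-\alpha/2}\max(1,L'/L)^{\beta+\kappa}\lesssim L^{-\eps/2}.
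\]
This proves \eqref{res}. Next, the product estimates in Besov spaces give
\begin{align*}
\Big|\int\wick{w^2}(\chi h)^2\Big|&\lesssim\|\wick{w^2}\|_{\mathcal C^{-2\beta-\kappa}}\|\chi h\|_2\|h\|_{H^{\alpha/2}},\\
\Big|\int w\theta^3\Big|&\lesssim\|w\|_{\mathcal C^{-\beta-\kappa}}\|\theta\|_4^2\big(\|Z\|_{\mathcal C^{\beta+\eps}}+\|\chi h\|_2^{1/2}\|h\|_{H^{\alpha/2}}^{1/2}\big),
\end{align*}
and $\|\chi h\|_2\le\|\theta\|_4+\|z\|_2$. By Young's inequality,
\[
\E|\mathcal E|+\E F(W_0+\Theta)\le C+\E\Big[\frac14\int\|l_s\|^2_2ds+\frac18\|\theta\|_4^4\Big].
\]
For $F$ we used $H^{\alpha/2}\subset\mathcal C^{-\beta}$. So the infimum is at least $c_N-C$ for $G=V^N-F$. Taking $l=0$ shows that it is at most $c_N+C$ for $G=V^N$. This gives \eqref{expm}.

Let $H$ be the truncated Hamiltonian. Integration by parts in the $k$th mode, together with \eqref{expm}, gives
\[
\E|\partial_tu_k|^2=\E|\nabla_kH|^2=\E\Delta_kH=2\om_k+4\chi_k^2\,\E\int(|\chi u|^2-\sigma^N)\lesssim\om_k .
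\]
By stationarity, outside an event of probability $\nu/2$ we have $\int_{-T}^T\|\partial_tP_Lu\|_\infty^2dt\le C_{\nu,T}L^7$ for all $L$. It therefore suffices to bound $P_Lu$ at $O(TL^7)$ times. This follows from \eqref{expm} and a union bound, since $\kappa'>\kappa$.
\end{proof}

\subsection{Gaussian coordinates}
Put $\sigma_t=\E|\chi e^{-t\om}W(x)|^2\lesssim L_t^{2\beta}$ and $\mathcal U^1_t(v)=\frac14\int(|v|^4-4\sigma_t|v|^2)$. Discarding constant terms, define
\[
\mathcal U^n_t=-\int_0^t\mathcal G_{s,t}\sum_{n'+n''=n}\big\langle\nabla\mathcal U_s^{n'},\chi^2e^{-2s\om}\nabla\mathcal U_s^{n''}\big\rangle\,ds,
\]
where $\mathcal G_{s,t}$ is convolution with the Gaussian measure of covariance $2\int_s^t\chi^2e^{-2r\om}dr$. Let $V_t^n(u)=\mathcal U^n_t(\chi e^{-t\om}u)$ and $V_t=\sum_{n\le200}V^n_t$. Then $V_0=V^N$. With $\mathcal L=\Delta-\jb{\om u,\nabla}$ we have, modulo functions of $t$,
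\begin{equation}\label{pol}
\partial_tV_t=\mathcal LV_t-|\nabla V_t|^2+\mathcal E_t,\qquad \mathcal E_t=\sum_{\substack{n',n''\le200\\n'+n''>200}}\jb{\nabla V^{n'}_t,\nabla V_t^{n''}} .
\end{equation}

The part of $\mathcal U^n_t$ of degree $k$ is given by a translation-invariant measure on $(\T^2)^k$. Only even $k\le2n+2$ occur. For $t\le1$, the total variation of this measure is
\begin{equation}\label{ker}
O\big(L_t^{(4-k)\beta-2(\beta+\eps)(n-1)}\big).
\end{equation}
This follows by induction. Joining two kernels through $\chi^2e^{-2s\om}$ multiplies their norms, up to a constant. A contraction by $\mathcal G_{s,t}$ lowers $k$ by two and costs $L_s^{2\beta}$. The $s$-integral then has the form $\int_0^tL_s^e\,ds/s$, where $e$ is the exponent in \eqref{ker}, and $e\le-2\eps$ for $n,k\ge2$. By dominated convergence, the kernels also converge in total variation as $N\to\infty$, to limits independent of $\chi$.

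Translation-invariant measures obey H\"older's inequality. Write $\nabla^2V_t=\chi e^{-t\om}H_t\chi e^{-t\om}$, and let $H^1_t$ be the contribution of $n=1$. On bounded subsets of $X$, \eqref{heat} and \eqref{ker} give
\begin{equation}\label{bds}
\begin{gathered}
\|P_L\nabla V_t\|_\infty\lesssim(1+tL^\alpha)^{-2}L_t^{3\beta+C\kappa},\qquad|\mathcal E_t|\lesssim L_t^{-100},\\
\|H_t\|_{L^p\to L^p}\lesssim L_t^{2\beta+C\kappa},\qquad\|H_t-H_t^1\|_{L^2\to L^2}\lesssim L_t^{-2\eps+C\kappa}.
\end{gathered}
\end{equation}
The same bounds hold for all derivatives in directions of unit $X$ norm.

Fix $b\ge2$ and a large absolute constant $C'$. Since $3\beta<\alpha$, there is $t_*=t_*(b)>0$ such that the flow $\partial_su_s=\nabla V_s(u_s)$, $0\le s\le t_*$, exists in both directions from the ball $\|u\|_X\le C'b$, and moves points by at most $1$ in $X$. Write
\[
W=u_{t_*}=\Xi(u_0),\qquad u_0=\mathcal T(W),\qquad\varphi_s(W)=u_s-W,
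\]
and $S(W)=V_{t_*}(W)-\int_0^{t_*}\mathcal E_s(u_s)\,ds$. Along the flow, the logarithm of a density with respect to $\mu$ has derivative $-\mathcal LV_s$. By \eqref{pol}, the image of $\rho_N$ under $\Xi$ is therefore a multiple of $e^{-S}\mu$.

The truncated equation is the divergence, with respect to $\rho_N$, of the constant bivector $\J$. This description does not depend on coordinates. With $A=\nabla\Xi$ and $g=\om^{1/2}W$, the equation thus becomes
\begin{equation}\label{geq}
\partial_tg=\J\om g+\dv(Q)+(\J\om+Q)\nabla_gS,\qquad Q=\om^{1/2}(A\J A^T-\J)\om^{1/2}.
\end{equation}

\begin{prop}\label{struct}
Let $\|h\|_-=\sup_LL^{-10}\|P_Lh\|_{L^{p_0}}$. The following hold for $\|W\|_X\le C'b$, with constants depending on $b$.
\begin{enumerate}
\item The maps $\varphi_s:X\to\mathcal C^{\beta+\eps}$ are bounded together with all derivatives. If $W-W'$ has frequencies $\gtrsim L$, then $\|\varphi_s(W)-\varphi_s(W')\|_\infty\lesssim L^{-\beta-\eps}$.
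\item $|S|\lesssim1$, and $|\nabla^nS[h_1,\dots,h_n]|\lesssim\|h_1\|_-\prod_{i\ge2}\|h_i\|_X$.
\item With $m_s=\chi\om^{1/2}e^{-s\om}$ and $v_s=\chi e^{-s\om}(W+\varphi_s)$,
\[
Q=4\J\int_0^{t_*}m_s\,(|v_s|^2-\sigma_s)\,m_s\,ds+Q^{\rm st},
\]
where $\om^\kappa Q^{\rm st}\om^\kappa$ is bounded in operator norm together with all its derivatives in $X$. Also, $\nabla\mathcal T$ is bounded on $H^{\alpha/2}$.
\item As $N\to\infty$, the maps $\Xi$, $\mathcal T$, $\varphi_s$, $S$ and the entries of $Q^{\rm st}$ converge, with their derivatives, uniformly on compact sets. The limits do not depend on $\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), insert \eqref{bds} in $\varphi_s=-\int_s^{t_*}\nabla V_r(u_r)dr$ and in its derivatives. Use Gronwall's inequality and $3\beta-\alpha=-\beta-2\eps$. For the difference, also use $\|e^{-r\om}(W-W')\|_\infty\lesssim L_r^{\beta+2\kappa}\min(1,L_r/L)^2$.

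For (2), note that $\mathcal E_s(u_s)$ depends on $W$ only through $e^{-r\om}W$ with $r\ge s$. The direction $h_1$ therefore costs at most $L_s^{11}$, which is absorbed by $L_s^{-100}$.

For (3), let $A(s,r)$ be the linearized flow, which is bounded on $L^2$. Write $A=I+A_1+A_2$, where
\[
A_1=\int_0^{t_*}\nabla^2V_s\,ds,\qquad A_2=\iint_{r<s}\nabla^2V_s\,A(s,r)\,\nabla^2V_r\,dr\,ds .
\]
Then
\[
A\J A^T-\J=(A_1\J+\J A_1)+(A_2\J+\J A_2^T)+(A-I)\J(A-I)^T .
\]
In the last two terms, each outer factor $\om^{1/2+\kappa}$ meets its own factor $\nabla^2V$, and
\[
\int_0^{t_*}\|\om^{1/2+\kappa}\nabla^2V_s\|_{\rm op}\,ds\lesssim\int_0^{t_*}L_s^{-\eps+C\kappa}\frac{ds}s<\infty .
\]
This also bounds $\nabla\mathcal T$. In the first term, the part $H_s-H_s^1$ contributes $\int L_s^{-2\eps+C\kappa}ds/s$. Finally $H^1_sh=2(|v_s|^2-\sigma_s)h+v_s^2\bar h$, and the antilinear part anticommutes with $\J$. This leaves the stated main term.

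Part (4) follows from the convergence of the kernels, dominated convergence and the uniform bounds on the derivatives.
\end{proof}

\subsection{Finite-dimensional models}
We first choose sets of frequencies whose boundaries are not crossed by slow resonances. This is a simple case of Bourgain's separated clusters \cite{B99}.

\begin{lem}\label{cluster}
Let $M$ be large and $\ell=M^{1/100}$. There is a set $\mathfrak B_M\subset\Z^2$, containing the ball of radius $M$ and contained in the ball of radius $2M$, with the following property. If $k\in\mathfrak B_M$, $l\notin\mathfrak B_M$ and $|k-l|\le\ell^3$, then $|\om_k-\om_l|>\ell^{18}$.
\end{lem}

\begin{proof}
Join $k$ and $l$ if $|k-l|\le\ell^3$ and $|\om_k-\om_l|\le\ell^{18}$. An edge $m$ at a point with $|k|\sim M$ satisfies $|m\cdot k|/|k|\lesssim\ell^{18}M^{-1/3}$. Two edges at $k$ thus have determinant $O(\ell^{21}M^{-1/3})=o(1)$, so they are parallel. Hence a path in the region $|k|\sim M$ lies on a line which is almost perpendicular to $k$ at every vertex. Along it, $|k|$ changes by a factor $1+o(1)$. Let $\mathfrak B_M$ be the union of the components which meet the ball of radius $M$.
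\end{proof}

Let $\zeta_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Put
\[
\widehat W=\sum_L\zeta_0\Big(\big(\|P_LW\|_{L^{p_0}}/(2bL^{\beta+\kappa})\big)^{p_0}\Big)P_LW .
\]
Then $\|\widehat W\|_X\le C'b$ always, and $\widehat W=W$ when $\|W\|_X\le2b$. This map has bounded derivatives on $X$, also when one direction and the value are measured in $\|\cdot\|_-$. So the bounds of Proposition \ref{struct} hold globally for $\varphi_s(\widehat W)$, $S(\widehat W)$ and $Q^{\rm st}(\widehat W)$.

Let $\Pi$ be the projection on a finite set of frequencies. Put
\[
w_s=\chi e^{-s\om}\Pi W,\qquad f_s=\chi e^{-s\om}\varphi_s(\widehat{\Pi W}),\qquad S^\Pi=S(\widehat{\Pi W}),
\]
and $Q^\Pi=Q_2^\Pi+Q_1^\Pi+Q_0^\Pi$, where
\begin{gather*}
Q_2^\Pi=4\J\int_0^{t_*}m_s(|w_s|^2-\E|w_s|^2)m_s\,ds,\qquad Q_1^\Pi=8\J\int_0^{t_*}m_s\operatorname{Re}(w_s\bar f_s)m_s\,ds,\\
Q_0^\Pi=4\J\int_0^{t_*}m_s|f_s|^2m_s\,ds+Q^{\rm st}(\widehat{\Pi W}).
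\end{gather*}
The \emph{model at level $M$} is the following vector field on the range of the projection $\Pi$ on $\mathfrak B_M$:
\begin{equation}\label{model}
Y^\Pi=\J\om g+\dv(\Pi Q^\Pi\Pi)+B^\Pi,\qquad B^\Pi=\Pi(\J\om+Q^\Pi)\nabla_gS^\Pi .
\end{equation}
It preserves $e^{-S^\Pi}\mu$, and this density is bounded above and below in terms of $b$. If $M\ge10N$, then \eqref{model} agrees with \eqref{geq} while $\|W\|_X<2b$, and the remaining modes evolve freely. As $N\to\infty$ with $M$ fixed, $Y^\Pi$ converges locally uniformly with its derivatives.

\section{Counting and tensor estimates}\label{s4}

\subsection{Counting estimates}

\begin{lem}\label{count}
The following hold uniformly in $\lambda\in\R$ and $P\ge1$.
\begin{enumerate}
\item Let $\xi\in\Z^2\setminus\{0\}$, $T>0$ and $G=|\xi|(|\xi|+P)^{\alpha-2}$. A ball of radius $1\le r\lesssim P$ contains $O(r(1+T/G))$ lattice points $q$ with $\jb q\sim P$ and $|\om_{q+\xi}-\om_q-\lambda|\le T$.
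\item For every $a\in\Z^2$, there are $O(P^{2/3}\log^2(2P))$ lattice points $p$ with $|p|\le P$ and $|\om_p+\om_{a-p}-\lambda|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $P$ is large. By convexity, $q\mapsto\om_{q+\xi}-\om_q$ increases in the direction $\xi$. For $|q|\sim P$, its derivative in that direction is $\gtrsim G$, and its gradient is $O(G)$. The unit squares around the points lie in the set where the function is $\lambda+O(T+G)$. Slicing in the direction $\xi$ bounds the area of this set by $O(r(T+G)/G)$.

(2) We use the theorem of Branton--Sargos \cite{BS}; see also \cite[Chapter 5]{Bor}. If $|\gamma''|\sim\Delta$ on an interval of length $r$, and $0<\delta<\frac14$, then the number of integers $n$ in the interval with $\operatorname{dist}(\gamma(n),\Z)\le\delta$ is
\[
O\big(r\Delta^{1/3}+r\delta+(\delta/\Delta)^{1/2}+1\big).
\]
By symmetry, assume $|p|\le|a-p|$. Restrict to $|p|\sim P'$, where $1\ll P'\le P$ is dyadic. This region is covered by $O(1)$ squares on which the Hessian of $f(p)=\om_p+\om_{a-p}$ is comparable to $\Lambda I$, with $\Lambda=(P')^{\alpha-2}$.

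On each square, the set $|\nabla f|\lesssim G$ has diameter $O(G/\Lambda)$. So apart from $O(1)$ points, we need only consider $O(\log P')$ dyadic values of $G$. For each of them, the set $|\nabla f|\sim G$ is covered by $O(1)$ squares of side $r=c\min(P',G/\Lambda)$, on whose doubles one partial derivative has size $G$.

If $rG\lesssim1$, such a square has $O(r^2+1)=O(1/\Lambda)$ points. Otherwise the points lie within $\delta\sim1/G$ of a graph with $|\gamma''|\sim\Lambda/G$. If $\delta\ge\frac14$, there are $O((r+1)\delta)$ of them. If $\delta<\frac14$, we apply the theorem. In all cases the count is $O(r^{2/3}+1/\Lambda)=O((P')^{2/3})$, because $2-\alpha\le\frac23$.
\end{proof}

\subsection{Random tensor estimates}
Fix $K\ge2$ and put $M_+=M^K$. Let $\Pi$, $\Pi_+$ and $\Pi_\ell$ be the projections on $\mathfrak B_M$, on $\mathfrak B_{M_+}$ and on the ball of radius $\ell=M^{1/100}$. Let $E$ and $E_+$ be the ranges of $\Pi$ and $\Pi_+$. All matrices are compressed to $E_+$, and $\Pi'=\Pi_+-\Pi$.

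We use the noncommutative Khintchine inequality in polynomial dimension:
\[
\Big\|\sum_pg_pA_p\Big\|_{\rm op}\prec\Big\|\sum_pA_p^*A_p\Big\|^{1/2}+\Big\|\sum_pA_pA_p^*\Big\|^{1/2}.
\]
After decoupling, two applications show that the matrix $\big(\sum_{p,q}a_{klpq}\wick{g_p\bar g_q}\big)_{kl}$ has operator norm $\prec$ the largest norm of the four flattenings $k|lpq$, $kpq|l$, $kq|lp$, $kp|lq$ of $a$. See \cite[Proposition 4.14]{DNY22} and \cite{Ka}.

\begin{prop}\label{Q}
For $\varpi\in\{\Pi_\ell,\Pi,\Pi_+\}$ there are antisymmetric matrices $\widetilde Q^\varpi=\widetilde Q_2^\varpi+Q_1^\varpi+Q_0^\varpi$, with $\widetilde Q_2^\varpi$ quadratic in $\varpi g$, such that $\dv(\varpi\widetilde Q^\varpi\varpi)=\dv(\varpi Q^\varpi\varpi)$ and
\begin{gather}
\av{\widetilde Q^\varpi}\prec1,\qquad\av{\widetilde Q^\varpi-\widetilde Q^{\Pi_\ell}}\prec\ell^{-c},\label{Q1}\\
\av{\Pi\widetilde Q^{\Pi_\ell}\Pi'}\prec\ell^{-c},\label{Q2}\\
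|B^\Pi|+|B^{\Pi_+}|\prec1,\qquad|B^{\Pi_+}-B^\Pi|\prec M^{-c}.\label{Q3}
\end{gather}
The exponent $c$ does not depend on $K$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of $\widetilde Q_2$.} The entries of $Q_2^\varpi$ are $-4i\sum_{p-q=k-l}\pi x\,\wick{g_p\bar g_q}$, with $p,q$ in the set defining $\varpi$. Here $\Sigma=\om_k+\om_l+\om_p+\om_q$ and
\[
\pi=\frac{\chi_k\chi_l\chi_p\chi_q(1-e^{-t_*\Sigma})}{(\om_k\om_l\om_p\om_q)^{1/2}},\qquad x=\frac{\om_k\om_l}\Sigma .
\]
The $k$th component of the divergence is $-4i\sum\pi x\,\wick{g_lg_p\bar g_q}$. It depends only on the symmetrization of $x$ in $(l,p)$. Put $m=k-l$ and $m'=k-p$, and define $\widetilde Q_2$ by replacing $x$ with
\[
\tilde x=\begin{cases}x-\min(\om_k\om_l,\om_p\om_q)/\Sigma,&|m'|<|m|,\\
x+\min(\om_k\om_p,\om_l\om_q)/\Sigma,&|m'|>|m|,\\
x,&|m'|=|m|.\end{cases}
\]
The symmetrization is unchanged, and so is the symmetry $(k,p)\leftrightarrow(l,q)$. Thus the matrix stays antisymmetric and has the same divergence. We have $0\le\tilde x\le\om_k(\om_l+\om_p)/\Sigma\le\om_k$, and likewise $\tilde x\le\om_l$. Hence $a=\pi\tilde x$ satisfies
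\begin{equation}\label{weight}
a^2\le\frac y{\om_p\om_q},\qquad y=\frac{\tilde x}{\max(\om_k,\om_l)}\le\frac{\min(\om_k,\om_l)}{\max(\om_k,\om_l)} .
\end{equation}
Moreover, $\tilde x\le|\om_k-\om_p|+|\om_l-\om_q|$ when $|m'|<|m|$.

\emph{Step 2: the quadratic part.} Restrict to $\jb p\sim P_1$ and $\jb q\sim P_2$, and let $P=\max(P_1,P_2)$. Integration over an interval of length $h$ multiplies $a$ by a factor $O(\min(h,|\Omega|^{-1}))$, where $\Omega=\om_k-\om_l-\om_p+\om_q$. We show that each flattening has squared norm $O(hP^{-c})$, up to powers of $\log M$. Summing over $P$, or over $P\gtrsim\ell$, then gives the quadratic part of \eqref{Q1}.

For $k|lpq$, it suffices to bound the sum of $a^2$ over $|\Omega-\lambda|\le1$, for fixed $k$ and $\lambda$. For each $q$ there are $O(P_1^{2/3})$ choices of $p$, by Lemma \ref{count}(2). If $P_2\lesssim P_1$, the sum is
\[
O(P_2^{2-\alpha}P_1^{2/3-\alpha})=O(P^{8/3-2\alpha}).
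\]
If $P_2\gg P_1$, then $\om_{q+k}-\om_q$ lies in a fixed interval of length $O(P_1(\jb k+P)^{\alpha-1})$. By Lemma \ref{count}(1), or trivially if $k=0$, there are $O(PP_1(\jb k+P)/\jb k)$ choices of $q$. Since $|k-l|\gtrsim P$, \eqref{weight} gives $y\lesssim\jb k/(\jb k+P)$. The sum is then $O(P^{1-\alpha}P_1^{5/3-\alpha})=O(P^{8/3-2\alpha}+P^{1-\alpha})$. The flattening $kpq|l$ is symmetric to this one.

The flattening $kq|lp$ is block diagonal in $k+q=l+p$. We bound each block in Hilbert--Schmidt norm. Fix the smaller of $p$ and $q$, and count the larger by Lemma \ref{count}(2). This gives $hP^{8/3-2\alpha}$ again.

The flattening $kp|lq$ is block diagonal in $m'=k-p=l-q$. If $m'=0$, then $\tilde x=0$ unless $p=q$, and the bound is trivial. Otherwise $\Omega=e_p-e_q$, where $e_p=\om_{p+m'}-\om_p$. By Schur's test, the squared norm is at most $h^2n_1n_2\sup a^2$, up to logarithms. Here $n_1$ bounds the number of $p$ with $e_p$ in an interval of length $1/h$, for fixed $q$, and $n_2$ is defined symmetrically.

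Let $P'=\min(P_1,P_2)$. By Lemma \ref{count}(1), the two counts are bounded by
\[
P+\frac{P^{3-\alpha}}{h\min(|m'|,P)}\qquad\text{and}\qquad\min\Big((P')^2,\ \frac{(P')^{3-\alpha}}h\Big).
\]
So the squared norm is at most
\[
h\Big(P^{1-\alpha}(P')^{3-2\alpha}+\frac{P^{5-3\alpha}}{\min(|m'|,P)}\Big)\sup y .
\]
The first term is $O(h(P^{1-\alpha}+P^{4-3\alpha}))$. The second is $O(hP^{4-3\alpha})$ if $|m'|\gtrsim P$. The same holds for the entries with $|m'|\ll P$ and $|m'|<|m|$, since there $y\lesssim|m'|/P$ by Step 1.

The remaining entries have $|m|\le|m'|\ll P$. Then $P'\sim P$, and each of $p$, $q$ lies within $r=|m'|$ of the other. Thus $n_i\lesssim\min(r^2,r+P^{2-\alpha}/h)$. It follows that $h^2n_1n_2\lesssim hr^2P^{2-\alpha}$, and the squared norm is again $O(hP^{4-3\alpha})$.

\emph{Step 3: the remaining parts of \eqref{Q1}.} On $E_+$ we have $\|s^{1/2}m_s\|^2\lesssim\min(1,sM_+^\alpha)$, so the $s$-integral costs only a logarithm. The bounds for $Q_0$ hold without time averaging. They follow from Proposition \ref{struct} and $\|(\varpi-\Pi_\ell)W\|_X\prec\ell^{-\kappa}$.

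In $Q_1$, split $w_s$ into sharp dyadic shells $|p|\sim L$. Each has $L^\infty$ norm $\prec L^\beta$. Replace $f_s$ by the function $f$ computed from the modes below the shell. By Proposition \ref{struct}(1) the error is $\prec L^\beta L^{-\beta-\eps}$. In the same way, changing $\varpi$ to $\Pi_\ell$ inside $f_s$ changes the contribution of all shells $L\le\ell$ by $\prec\ell^{-\eps}$. It remains to prove the bound $L^{-c}$ for one shell and for the product $w_s\bar f$; the conjugate product is its adjoint.

Condition on the lower modes and apply the Khintchine inequality. Let $u$ be a unit vector, and
\[
G(t)=\mathbf 1_I(t)\,\bar f(\mathcal R_tg)\,n_s\mathcal R_tu,\qquad n_s=e^{-csL^\alpha}s^{1/2}m_s .
\]
Then $|n_s(l)|\lesssim\min(1,\jb l/L)^{\alpha/2}$. Since $f$ is bounded in $\mathcal C^{\beta+\eps}$ and $\beta+\eps<\alpha/2$,
\[
\|G(t)\|_2\lesssim1,\qquad\|P_{L'}G(t)\|_2\lesssim(L'/L)^{\alpha/2}+L^{-\beta-\eps}\quad(L'\le L).
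\]
Recall the large sieve inequality: if every unit interval contains at most $n$ of the points $\lambda_p$, and $G$ is supported in $[-1,1]$, then $\sum_p|\int e^{it\lambda_p}G\,dt|^2\lesssim n\|G\|_{L^2}^2$. Together with Lemma \ref{count}(1), it bounds the first square function by
\begin{align*}
L^{-\alpha}\sum_\xi\sum_{|p|\sim L}\Big|\int e^{it(\om_{p+\xi}-\om_p)}G_\xi\,dt\Big|^2&\lesssim L^{-\alpha}\sum_\xi\Big(L+\frac{L^2}{\jb\xi}\Big)\|G_\xi\|_{L^2_t}^2\\
&\lesssim|I|(L^{1-\alpha}+L^{-2\eps}).
\end{align*}
For the adjoint, the phases are $\om_{\xi-p}+\om_p$, and Lemma \ref{count}(2) gives $|I|L^{2/3-\alpha}\log^2(2L)$. This proves \eqref{Q1}.

\emph{Step 4: proof of \eqref{Q2}.} The part $Q^{\rm st}\Pi'$ is $O(M^{-\kappa})$. In the other parts, replace $f_s$ by $P_{\le\ell^2}f_s$, at a cost $\prec\ell^\beta\ell^{-2\beta-2\eps}$. The matrix is then complex linear and supported in $|k-l|\lesssim\ell^2$. Its entries, and their derivatives along $\mathcal R_t$, are $\prec\ell^4$. By Lemma \ref{cluster}, each entry carries a phase $e^{it(\om_k-\om_l)}$ with $|\om_k-\om_l|>\ell^{18}$. Integration by parts and Schur's test give $\ell^8\min(|I|,\ell^{-18})\le\ell^{-1}|I|^{1/2}$.

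\emph{Step 5: proof of \eqref{Q3}.} By Proposition \ref{struct}(2), $\nabla_gS^\varpi$ is bounded in $H^9$. By \eqref{heat},
\[
\|\om^\kappa Q^\varpi\om^{-1/2}\|_{\rm op}\prec1+\int_0^{t_*}s^{-1/2-\kappa}L_s^{2\beta+C\kappa}ds\lesssim1 .
\]
For $\varpi=\Pi_+$ and $\varpi=\Pi$, the vectors differ by $\prec M^{-\kappa}$ in $H^5$, and the operators by $\prec M^{-\kappa}$, because $\|\Pi'W\|_X\prec M^{-\kappa}$. The factor $\om^\kappa$ handles the outer projection.
\end{proof}

\section{The induction on scales}\label{s5}

\subsection{The inductive statement}
Fix $b$. Constants may depend on $b$ but not on $N$. The exponents $C_*,C_0,C_1,\dots$ depend only on $\alpha$ and $\kappa$, and in particular not on $K$. Choose $\vartheta>0$ such that all the gains in Proposition \ref{Q} are at least $M^{-\vartheta}$. Put
\[
\eta=\vartheta/60,\qquad M_{j+1}=M_j^K,\qquad\tau=M_0^{-C_*}.
\]
Times $s,t$ range over $[0,\tau]$, in either order. A \emph{cutoff} is a function $\zeta\in C_c^\infty([0,3))$.

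\begin{df}\label{good}
Let $\Phi_t$ be the flow of the model at level $M$. The level is \emph{good} if there is $\Gamma:E\to[0,\infty]$ such that $\Gamma_s=\Gamma\circ\Phi_{-s}$ has the following properties. (We set $\Gamma_s=\infty$ where the flow is undefined.)
\begin{enumerate}
\item[(a)] The sets $\{\Gamma_s\le a\}$, $a<3$, are closed. The set $\{\Gamma_s<3\}$ is open, and on it
\[
|\nabla^n\Gamma_s|+|\nabla^n\Phi_{t-s}|+|(\nabla\Phi_{t-s})^{-1}|\lesssim_nM^{C_0(n+1)}.
\]
\item[(b)] For every cutoff $\zeta$, the functions $\zeta(\Gamma_s)$, $\zeta(\Gamma_s)\Phi_{t-s}$ and $\zeta(\Gamma_s)(\nabla\Phi_{t-s})^{-1}$ are $M^\eta$-tame.
\end{enumerate}
The implicit constants are required to be the same for all levels.
\end{df}

\begin{prop}\label{step}
One can choose $K$, $C_*$ and the constants in Definition \ref{good} so that the following holds for all large $M_0$. The level $M_0$ is good, with $\Gamma=|g|^2/M_0^4$. If a level $M\ge M_0$ is good, then so is $M_+=M^K$. If $\Gamma^+$ and $\Phi^+$ denote its function and its flow, then w.o.p.
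\begin{equation}\label{concl}
\Gamma(\Pi g)\le1\quad\Longrightarrow\quad\Gamma^+(g)\le1\ \text{ and }\ \sup_{t\le\tau}\|\Phi_t^+g-\Phi_t\Pi g\|_X\le M^{-c}.
\end{equation}
\end{prop}

The rest of the section proves this. Property (b) at level $M$ is used only to obtain \eqref{concl}. Properties (a) and (b) at level $M_+$ are derived from (a) alone, and the constants in (a) do not depend on the previous level. This is why the constants stay fixed.

Call a function on $E_+$ \emph{elementary} if it has the form $\mathfrak e(Ag)$, where $A$ is a Fourier multiplier bounded by $1$ and, with $C$ independent of $n$,
\[
|\nabla^n\mathfrak e(x)[h_1,\dots,h_n]|\lesssim_nM_+^C(1+|x|)^C\prod_i\|h_i\|_X .
\]
By Proposition \ref{struct}, the entries of $Y^\varpi$, $\widetilde Q^\varpi$ and $B^\varpi$, their derivatives, and their compositions with $\mathcal R_t$ are finite sums of elementary functions. These are $R$-tame for every positive power $R$ of $M$. More generally:

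\smallskip
\noindent(E) \emph{If the law of $G$ has a bounded Gaussian density, and $\zeta(\Gamma_s)G$ is $R$-tame for all cutoffs $\zeta$, then $\zeta(\Gamma_s)\mathfrak e(AG)$ is $R$-tame.}
\smallskip

Indeed $\|AG\|_X\prec1$. So Lemma \ref{tame}(1), with a larger cutoff, gives $\|\mathbf D^nAG\|_X\prec R^n$ on the support of $\zeta(\Gamma_s)$. Then apply the chain rule.

\subsection{The reference flow}
Write $g=(y,\psi)$ with $y=\Pi g$ and $\psi=\Pi'g$. Let
\[
Y^0=\J\om g+\dv\big(\Pi\widetilde Q^\Pi\Pi+\Pi'\widetilde Q^{\Pi_\ell}\Pi'\big)+B^\Pi .
\]
Its flow is $\Phi^0_t(y,\psi)=(\Phi_ty,U_t(y)\psi)$, where $U_t$ is the orthogonal propagator of $\J\om+\Pi'\widetilde Q^{\Pi_\ell}(\Phi_ty)\Pi'$. It preserves $e^{-S^\Pi}\mu$. By Proposition \ref{Q}, the fields $Y^0$ and $Y^+=Y^{\Pi_+}$ are admissible. The difference of their matrices is
\[
\Pi_+(\widetilde Q^{\Pi_+}-\widetilde Q^{\Pi_\ell})\Pi_+-\Pi(\widetilde Q^\Pi-\widetilde Q^{\Pi_\ell})\Pi+\Pi\widetilde Q^{\Pi_\ell}\Pi'+\Pi'\widetilde Q^{\Pi_\ell}\Pi .
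\]
Hence Lemma \ref{short} applies to this pair with $\theta=M^{-\vartheta}$.

\begin{lem}
The function $\zeta(\Gamma_s)U_{t-s}$ is $R$-tame, where $R=M^{6\eta}$.
\end{lem}

\begin{proof}
Write $U_{t-s}$ as a product of $\lceil M^{5\eta}\rceil$ factors $U_h(\Phi_{ih}y)$ with $|h|\le M^{-5\eta}$. Apply Lemma \ref{short} to $Y^0$ and $F=\psi$. The operator $\mathcal D_h$ preserves linearity in $\psi$. So for every $A$, the matrix $U_h(y)$ is within $M^{-A}$ of a time integral of polynomials in elementary functions of $y$.

By (a) and variation of constants, $\zeta(\Gamma_s)U_h(\Phi_{ih}y)$ is $M^C$-tame. By (b), (E) and Lemma \ref{tame}(3), it is $M^\eta$-tame. Its operator norm is bounded, so Lemma \ref{tame}(1) gives $\|\mathbf D^nU_h(\Phi_{ih}y)\|_{\rm op}\prec M^{\eta n}$ on the support of any cutoff. Apply Leibniz's rule to the product. The undifferentiated factors have norm one.
\end{proof}

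\subsection{Expansion around the reference flow}
Consider products of a cutoff $\zeta(\Gamma_s)$ with boundedly many entries of
\[
\nabla^n\Gamma_s,\qquad\nabla^n\Phi^0_{r-s},\qquad(\nabla\Phi^0_{r-s})^{-1},\qquad\mathfrak e(A\Phi^0_{r-s}),\qquad r\in[0,\tau].
\]
Let $\mathfrak C_s$ consist of the sums and integrals of such products, with polynomially bounded total mass. Since $\nabla\Phi^0$ is block triangular, the last lemma, (b) and (E) show that the elements of $\mathfrak C_s$ are $R$-tame. The class is stable under derivatives and under multiplication by elementary functions. By the chain rule, composition with $\Phi^0_{t-s}$ maps $\mathfrak C_t$ to $\mathfrak C_s$.

\begin{lem}\label{dyson}
For each $A$ there is a linear map $\mathcal K_{s,t}:\mathfrak C_t\to\mathfrak C_s$ such that, if $F\prec a$,
\[
F\circ\Phi^+_{t-s}-\mathcal K_{s,t}F\prec M^{-A}a,\qquad\mathcal K_{s,t}F-F\circ\Phi^0_{t-s}\prec M^{-\vartheta/2}a .
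\]
If $F$ is constant near $\Phi^0_{t-s}g$, the second difference vanishes at $g$.
\end{lem}

\begin{proof}
Let $n=\lceil R^5\rceil$ and $h=(t-s)/n$. Denote by $\mathcal P^+_h$ and $\mathcal P^0_h$ the operators $F\mapsto\mathcal D_h(F\circ\mathcal R_h)$ of Lemma \ref{short}, taken to high order. Put $\mathcal Z=(\mathcal P^+_h-\mathcal P^0_h)\mathcal P^0_{-h}$. The two free rotations cancel, so $\mathcal Z$ is a differential operator which preserves every $\mathfrak C_r$. It annihilates constants and gains $M^{-\vartheta}$.

Apply Lemma \ref{short} first to $F\circ\Phi^0_h$ with time $-h$, and then with time $h$. Up to an arbitrary power of $M^{-1}$, we get
\[
F\circ\Phi^+_h=(I+\mathcal Z)(F\circ\Phi^0_h).
\]
Iterate $n$ times, expand, and let $\mathcal K_{s,t}$ be the sum of the terms with at most $j_0$ factors $\mathcal Z$. There are at most $n^j$ terms with $j$ factors. Each is $\prec M^{-\vartheta j}a$, since consecutive reference flows combine into one, which is bounded on $L^p$. Also $nM^{-\vartheta}\lesssim M^{-\vartheta/2}$.

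The total error is a telescoping sum of the one-step errors and of terms with $j_0+1$ factors, each composed with some $\Phi^+_r$. By invariance it is $\prec M^{-A}a$ when $j_0$ is large.
\end{proof}

Take $F=\zeta(\Gamma_t)$. For fixed $a<a'<3$, we find that w.o.p.
\begin{equation}\label{stay}
\Gamma_s(y)\le a\quad\Longrightarrow\quad\Gamma_t(\Pi\Phi^+_{t-s}g)\le a' .
\end{equation}
Now fix $\zeta$ equal to $1$ on $[0,2.5]$, and put $\Psi=\mathcal K_{s,t}(\zeta(\Gamma_t)g)$. On $\{\Gamma_s<2.5\}$ we have $\mathcal K_{s,t}\zeta(\Gamma_t)=1$. Hence $\Psi-\Phi^+_{t-s}\prec M^{-A}M_+$ there.

\begin{lem}\label{approx}
Given $A'$, one can choose $\Psi$ and a matrix $\Lambda\in\mathfrak C_s$ with the following properties on $\{\Gamma_s<2\}$. With $x=\Psi-\Phi_{t-s}y$ and $r=\partial_t\Psi-Y^+(\Psi)$,
\[
\|x\|_X\prec M^{-2c_0},\qquad\nabla\Psi,\ \Lambda\prec M_+^2,\qquad r,\ \nabla r,\ \Lambda\nabla\Psi-I\prec M^{-A'} .
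\]
Here $c_0=\min(\kappa,\vartheta)/4$. Moreover $\Psi=g$ when $t=s$.
\end{lem}

\begin{proof}
By invariance, $\|\Pi'\Phi^+_{t-s}\|_X\prec M^{-\kappa}$. For the low modes, apply Lemma \ref{dyson} to $\zeta(\Gamma_t)$ times a point value of $P_L\Pi W$, which is $\prec L^\beta$. This gives the bound on $x$. The bound on $\nabla\Psi$ follows from Lemma \ref{tame}(1).

By (a), every derivative of $\Psi$ in $g$ or $t$ costs at most $M_+^C$, with $C$ independent of $A$, apart from one overall polynomial factor. The same holds for the $t$-derivatives of $\Phi^+$ in $L^p$, by invariance. The Landau--Kolmogorov inequality in $t$ gives $\partial_t(\Psi-\Phi^+)\prec M^{-A}M_+^C$; recall that $\tau^{-1}\le M^{C_*}$. So $r\prec M^{-A}M_+^C$. Lemma \ref{tame}(1), applied with $M_+^C$ in place of $R$ and with a cutoff, gives the same bound for $\nabla r$.

Let $\Psi^b\in\mathfrak C_t$ be the approximation of the backward flow $\Phi^+_{s-t}$, with accuracy $M^{-A}$. Then construct $\Psi$ and $\Lambda=\mathcal K_{s,t}(\nabla\Psi^b)$ with an accuracy so much higher that the polynomial Lipschitz constants of $\Psi^b$ and $\nabla\Psi^b$ do not matter. By \eqref{stay}, on $\{\Gamma_s<2.2\}$ we have
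\[
\Psi^b\circ\Psi-g\prec M^{-A}M_+,\qquad(\nabla\Psi^b)\circ\Psi-\Lambda\prec M^{-A}.
\]
Since $\mathbf D^n\Psi\prec M_+R^n$, the function $\Psi^b\circ\Psi$ is $M_+^C$-tame with $C$ independent of $A$. We may therefore differentiate the first relation by Lemma \ref{tame}(1), at a cost $M_+^C$. Take $A$ large. Finally $\Lambda\prec M_+^2$, because $\nabla\Psi^b\prec M_+^2$.
\end{proof}

\subsection{A robust set of low modes}
In $\Psi$ and $\Lambda$, replace each $\mathfrak e(A\Phi^0)$ by its Taylor polynomial in the variable $U\psi$. Since $\|AU\psi\|_X\prec M^{-\kappa}$, a high enough order makes the errors smaller than any given power of $M$. By Lemma \ref{tame}(1), the same is true for their derivatives. So Lemma \ref{approx} still holds.

Likewise, define $\tilde r$ by replacing $Y^+(\Psi)$ in $r$ with its Taylor polynomial in $x$ at the point $\Phi_{t-s}y$, of a high order $n_0$. Fix a cutoff $\zeta_1$, equal to $1$ on $[0,1.8]$ and supported in $[0,2)$. With an exponent $C_2$ chosen below, let
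\[
\mathbf d_s=\zeta_1(\Gamma_s)\Big(M^{c_0}x,\ M_+^{-3}\nabla\Psi,\ M_+^{-3}\Lambda,\ M_+^{C_2}(\Lambda\nabla\Psi-I),\ M_+^{C_2}\tilde r,\ M_+^{C_2}\nabla\tilde r\Big).
\]
We measure the first entry in $X$, and take the supremum over $t$. For $A'$ and $n_0$ large, $\mathbf d_s\prec M^{-c_0}$.

The function $\mathbf d_s$ is a polynomial of bounded degree in $\psi$. Let $\|\cdot\|_\psi$ be the $L^2$ norm in $\psi$ alone. By (a), for every $y$,
\begin{equation}\label{crude}
\|\nabla_y^n\mathbf d_s(y)\|_\psi\lesssim_nM^{n_1+C_1n}.
\end{equation}
The exponent $n_1$ depends on $K$. The exponent $C_1\ge2C_0$ does not: derivatives in $y$ fall only on $\Gamma_s$, $\Phi$, $U$ and the low-frequency arguments of elementary functions. Put $C_3=C_1+4$ and
\[
G_s=\big\{y:\ \Gamma_s(y)\le\tfrac32,\quad\|\nabla_y^n\mathbf d_s(y)\|_\psi\le M^{C_3n}\ \text{ for }0\le n\le n_1\big\}.
\]
By \eqref{crude}, $\mathbf d_s$ and its derivatives are $M^{C_1+2}$-tame. Apply Lemma \ref{tame}(1) to one coordinate derivative at a time, and use $\dim E\lesssim M^2$. This shows that
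\begin{equation}\label{inG}
\Gamma_s(y)\le\tfrac32\quad\Longrightarrow\quad y\in G_s\qquad\text{w.o.p.}
\end{equation}
By Taylor's formula and \eqref{crude}, every $y$ within distance $M^{-C_3-1}$ of $G_s$ satisfies
\begin{equation}\label{robust}
\Gamma_s(y)\le1.7,\qquad\|\nabla^n_y\mathbf d_s(y)\|_\psi\lesssim_nM^{C_3n}\quad\text{for all }n .
\end{equation}

\begin{lem}\label{newton}
On the set where \eqref{robust} holds, the following is true w.o.p.\ for each $n$, with constants that do not depend on (b). The flow $\Phi^+_{t-s}$ exists for all $t$, it satisfies $\|\Phi^+_{t-s}g-\Phi_{t-s}y\|_X\le M^{-c_0/3}$, and for $0\le j\le n$,
\begin{gather*}
|\mathbf D^j\Phi^+_{t-s}|+|\mathbf D^j(\nabla\Phi^+_{t-s})^{\pm1}|\lesssim M_+^5M^{C_4j},\qquad|\mathbf D^j\Pi\Phi^+_{t-s}|\lesssim M^{C_4(j+1)}.
\end{gather*}
\end{lem}

\begin{proof}
A rotation of $(\psi,\psi')$ turns $\mathbf d_s$ into a trigonometric polynomial of bounded degree. By Bernstein's inequality, and the equivalence of moments for Gaussian polynomials with values in a normed space, \eqref{robust} implies $\mathbf D^j\mathbf d_s\prec M^{(C_3+2)j}$.

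Work in the algebra of Taylor series of order $n$ in the rotation angle $z$, with the submultiplicative norm
\[
\|F\|=\sum_{j\le n}M^{-(C_3+3)j}|\mathbf D^jF|/j! .
\]
W.o.p.\ we have $\|\mathbf d_s\|\le M^{c_0/2}$. Thus $x$ has $X$-valued norm at most $M^{-c_0/2}$. By (a), the nonconstant part of $\Phi_{t-s}y$ has bounded $X$-valued norm.

Consequently $Y^+$, $\nabla Y^+$ and $\nabla^2Y^+$ have norm $O(M_+^{C_5})$ at $\Psi+e$ whenever $\|e\|\le M_+^{-2}$. Choose $C_2=C_5+30$. For $n_0$ large, the Taylor remainder $r-\tilde r$ and its gradient are negligible. With $J=\nabla\Psi$, we conclude that
\[
\|J\|+\|J^{-1}\|\lesssim M_+^4,\qquad\|r\|+\|\nabla r\|\lesssim M_+^{1-C_2}.
\]
We have $\partial_tJ=\nabla Y^+(\Psi)J+\nabla r$. Writing $\Phi^+=\Psi+Jf$ therefore gives
\[
J\partial_tf=-r-(\nabla r)f+O\big(M_+^{C_5}\|Jf\|^2\big),\qquad f|_{t=s}=0 .
\]
A continuity argument yields $\|f\|\lesssim M_+^{5-C_2}$. Similarly $\nabla\Phi^+=JZ$, where $Z|_{t=s}=I$ and
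\[
\partial_tZ=J^{-1}\big((\nabla Y^+(\Phi^+)-\nabla Y^+(\Psi))J-\nabla r\big)Z .
\]
The coefficient of $Z$ is $O(M_+^{-1})$, so $Z^{\pm1}$ is bounded. All the claims follow, using $\Pi\Phi^+=\Phi_{t-s}y+\Pi(x+Jf)$ for the last one.
\end{proof}

\subsection{End of the proof of Proposition \ref{step}}
By mollification, choose smooth functions $\gamma_s:E\to[0,2]$ which vanish on $G_s$, equal $2$ outside its $M^{-C_3-2}$-neighbourhood, and satisfy $|\nabla^n\gamma_s|\lesssim_nM^{(C_3+5)n}$. Let $\mathcal S\subset[0,\tau]$ be a net, whose spacing is a large negative power of $M$. For a large even $q$, define
\begin{multline*}
\Gamma^+=\sum_{s\in\mathcal S}\Big[\gamma_s(\Pi\Phi_s^+)^q+|M_+^{-12}\Phi^+_s|^q\\+|M_+^{-12}\nabla\Phi_s^+|^q+|M_+^{-12}(\nabla\Phi^+_s)^{-1}|^q\Big].
\end{multline*}
We choose $q$ so that $(\#\mathcal S)^{1/q}\le M_+^{\eta/2}$. By H\"older's inequality, on $\{\Gamma^+<3\}$ the summation over $\mathcal S$ then costs at most $M_+^{\eta/2}$ per derivative.

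On $\{\Gamma^+<3\}$, the flow, its Jacobian and the inverse Jacobian are $O(M_+^{12})$ at the times of the net. If the net is fine enough, this persists at all times. The variational equations now give (a) at level $M_+$. The exponent $C_0$ is independent of $K$ and $C_3$, provided $K\ge C_3+5$.

The function $\Gamma_s$, and the derivatives of $\mathbf d_s$ up to order $n_1$, are polynomially Lipschitz in $s$. So for a fine enough net, $\Gamma^+_s(g)<3$ implies \eqref{robust} at time $s$, for every $s\in[0,\tau]$. Thus Lemma \ref{newton} applies on $\{\Gamma^+_s<3\}$. It controls every term of $\Gamma^+_s=\Gamma^+\circ\Phi^+_{-s}$, since
\[
(\nabla\Phi_{s'}^+)\circ\Phi^+_{-s}=\nabla\Phi^+_{s'-s}(\nabla\Phi^+_{-s})^{-1}.
\]
Hence, w.o.p., each application of $\mathbf D$ to the functions in (b) costs at most $M^{C_6}M_+^{\eta/2}$. On the exceptional event we use (a). Choosing $K\ge2C_6/\eta$ proves (b) at level $M_+$.

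Suppose now that $\Gamma(y)\le1$. By \eqref{stay}, \eqref{inG} and invariance, w.o.p.\ $\Pi\Phi_s^+g\in G_s$ for all $s\in\mathcal S$. The terms $\gamma_s$ then vanish. By Lemma \ref{newton} at time $0$, the other terms sum to $O(\#\mathcal S\cdot M_+^{-7q})\le1$. The same lemma gives the second part of \eqref{concl}.

It remains to treat the level $M_0$. There $\Gamma_s<3$ forces $|g|\lesssim M_0^2$. Take $C_*$ large. Then the vector field and its derivatives, multiplied by $\tau$, are small on this ball. W.o.p.\ they are also small in the algebra of Taylor series with weights $M_0^{-\eta j/2}$, because $\|g\|_X+\|g'\|_X\prec1$. Picard iteration gives (a) and (b). \qed

\section{Proof of the main results}\label{s6}

\subsection{The limit measure}
By Proposition \ref{apriori}, the measures $\rho_N$ are tight on $X$. On the ball $\|u\|_X<b$, the measure $\rho_N$ is a multiple of $\mathcal T_\#(e^{-S}\mu)$. For large $b$, the multiple is bounded in terms of $b$, because $|S|\lesssim1$ and $\rho_N$ has mass one.

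By Proposition \ref{struct}(4), any two limit points of $(\rho_N)$ are proportional on every such ball, even if they come from different functions $\chi$. They are therefore equal. This defines $\rho$.

\subsection{Construction of the global flow}

\begin{prop}\label{cont}
For all $T,\nu>0$ there is a continuous map $\Theta:X\to C([0,T];X)$, independent of $\chi$, such that
\[
\limsup_{N\to\infty}\rho_N\Big(\sup_{0\le t\le T}\|\mathcal F^N_tu-\Theta_tu\|_X>\nu\Big)\le\nu .
\]
\end{prop}

\begin{proof}
By Proposition \ref{apriori}, there is a compact set $\mathfrak K\subset\{\|u\|_X<b\}$ which contains the trajectory on $[0,T+1]$ with probability at least $1-\nu/2$. Use this $b$ in Section \ref{s5}. Let $\Pi_j$ and $\Phi^j$ be the projection and the flow at level $M_j$.

We have $\mu(|\Pi_0g|>M_0^2)\lesssim_AM_0^{-A}$. So by Proposition \ref{step}, outside an event of $\mu$-measure $O_A(M_0^{-A})$, we have $\Gamma\le1$ at every level, and
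\[
\sup_{t\le\tau}\|\Phi^{j'}_t\Pi_{j'}g-\Phi^j_t\Pi_jg\|_X\lesssim M_j^{-c}\qquad\text{for all }j'\ge j .
\]
While the trajectory stays in $\mathfrak K$, the true flow in the coordinates $g$ is $\Phi^{j'}$ on the range of $\Pi_{j'}$, for every large $j'$. It is free on the other modes, whose contribution tends to zero in probability as $j'\to\infty$.

For fixed $j$, the level-$j$ trajectories with $\Gamma\le1$ stay in a ball independent of $N$. Cut off the vector field outside that ball. As $N\to\infty$, the resulting flows converge uniformly, and $\Xi$ and $\mathcal T$ converge uniformly on compact sets. Compose the limits of $\Xi$, $\Pi_j$, $\Phi^j_t$ and $\mathcal T$, inserting the map $W\mapsto\widehat W$ before $\Xi$ and before $\mathcal T$. This gives a continuous map $\Theta^j:X\to C([0,\tau];X)$.

Write $u(t)=\mathcal F^N_tu$. By stationarity and the density bound, for each $i\le T/\tau$ we have
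\[
\sup_{t\le\tau}\|u(i\tau+t)-\Theta^j_tu(i\tau)\|_X\le C_bM_j^{-c},
\]
unless the trajectory leaves $\mathfrak K$ or an event of limiting probability $O_{b,A}(M_0^{-A})$ occurs. Since $\tau=M_0^{-C_*}$, we can fix $M_0$ so that these $O(T/\tau)$ events have total probability less than $\nu/2$.

Now compose the maps $\Theta^{j_i}$, choosing the levels backwards in time. Continuous maps are uniformly continuous at the compact set $\mathfrak K$. So we can take each $j_i$ so large that the later maps turn the error $C_bM_{j_i}^{-c}$ into an arbitrarily small one.
\end{proof}

Negative times are treated by complex conjugation. Let $\Theta$ and $\Theta'$ correspond to $\nu$ and $\nu'$. The set where they differ by more than $\nu+\nu'$ is open, so its $\rho$-measure is at most $\nu+\nu'$. Hence these maps converge in $\rho$-measure as $\nu\to0$. We call the limit $\mathcal F$.

Let $u_N\to u$ be as in Theorem \ref{thm2}(1), and take $\kappa$ so small that $X\subset H^s$. By tightness, the convergence holds in probability in $X$. Thus $\Theta u_N\to\Theta u$, and Proposition \ref{cont} gives (1). Such sequences $u_N$ exist by Skorokhod's theorem, so (1) determines $\mathcal F$.

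\subsection{Invariance and group property}
The random variables $\mathcal F^N_{t'}u_N$ have laws $\rho_N$ and converge in probability to $\mathcal F_{t'}u$. So $\mathcal F_{t'}u$ has law $\rho$. Applying (1) to this new sequence gives $\mathcal F_{t+t'}u=\mathcal F_t\mathcal F_{t'}u$ almost surely. This proves (3).

\subsection{The nonlinearity}
Fix $k$ and $b$. For $|k|\ll n\le n'\le2n$, let $F=(\mathcal N_{n'}-\mathcal N_n)_k$. We claim that, uniformly in $N$,
\begin{equation}\label{nl}
\int_{\|u\|_X<b}|F|^2\,d\rho_N\lesssim_{k,b}n^{-c}.
\end{equation}
The ball $\|W\|_X\le b+1$ is convex, so the restriction of $\mu$ to it satisfies the Gaussian Poincar\'e inequality. By phase invariance, $F\circ\mathcal T$ has mean zero on this ball. Also $\nabla\mathcal T$ is bounded on $H^{\alpha/2}$. It therefore suffices to bound $\nabla F$ in $L^2(\mu;H^{-\alpha/2})$.

The gradient of $(\mathcal N_n)_k$ is a combination of $\chi_n(e^{\pm ik\cdot x}\wick{v^2})$, with $v=\chi_n(W+\varphi_0)$ and with conjugates. The Gaussian terms $\wick{(\chi_nW)^2}$ converge in $L^2(\mu;H^{-\alpha/2+\kappa})$ at a polynomial rate, because $2\beta<\alpha/2$. So do the other terms, because $W\in\mathcal C^{-\beta-2\kappa}$ and $\varphi_0$ is bounded in $\mathcal C^{\beta+\eps}$. This proves \eqref{nl}.

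The bound passes to $\rho$ by weak convergence. Summing it over dyadic scales completes the proof of Theorem \ref{thm1}.

Finally, consider the truncated equation in integrated form,
\[
u_k(t)=u_k(0)-i\int_0^t\big(\om_ku_k+\mathcal N_N(u)_k\big)dt' .
\]
Restrict to the event that the trajectory stays in the ball of radius $b$, whose probability is close to one. By \eqref{nl} and stationarity, replacing $\mathcal N_N$ with $\mathcal N_n$ changes the integral by $O(n^{-c})$ in mean, uniformly in $N\ge n$. Let $N\to\infty$, using (1) and the continuity of $\mathcal N_n$. Then let $n\to\infty$, using \eqref{nl} for $\rho$ and its invariance. Letting $b\to\infty$ proves (2), and completes the proof of Theorem \ref{thm2}. \qed

\end{document}
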